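\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,parskip}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Mob}{\widetilde{\mathrm{Mob}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\loc}{\mathrm{loc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Spinorial Yamabe Problem Has Counterexamples in Every Dimension}
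\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the strict spinorial Aubin inequality fails in every dimension $n\geq 2$. For each $k\geq 1$ we construct a conformally flat spin manifold diffeomorphic to $\#_k(S^1\times S^{n-1})$ whose B\"ar--Hijazi--Lott invariants, for both signs of the Dirac spectrum, equal that of the round sphere and are not attained. In dimension $2$ this happens on a non-empty open set of conformal structures, for every even spin surface of positive genus. Finally, we determine exactly which spin structures on our higher-dimensional examples have this property.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conformal covariance of the Dirac operator links its spectrum to the Yamabe problem, to Killing spinors and, in dimension $2$, to surfaces of constant mean curvature \cite{Hij86,Lot86,Bar92,Amm09}. For a closed spin manifold $(M^n,g,\sigma)$ the basic quantities are the \emph{B\"ar--Hijazi--Lott invariants}
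\[
\lambda_{\min}^{\pm}(M,[g],\sigma):=\inf_{\tilde g\in[g]}|\lambda_1^{\pm}(\tilde g)|\,\Vol(M,\tilde g)^{1/n},
\]
where $\lambda_1^+$ (resp.\@ $\lambda_1^-$) is the positive (resp.\@ negative) Dirac eigenvalue closest to zero. On the round sphere both are realized by Killing spinors and equal $\lambda_0:=\frac n2\Vol(S^n)^{1/n}$. Ammann, Grosjean, Humbert and Morel proved that $\lambda^{\pm}_{\min}\leq\lambda_0$ on every closed spin manifold \cite{Amm03,AGHM08}. Ammann showed in \cite{Amm09} that the \emph{strict} inequality
\begin{equation}\label{strict}
\lambda_{\min}^+(M,[g],\sigma)<\lambda_0
\end{equation}
yields a (possibly degenerate) minimizing metric, together with a least energy solution of the \emph{spinorial Yamabe equation}
\begin{equation}\label{SY}
D\psi=|\psi|^{\frac{2}{n-1}}\psi .
\end{equation}
The scalar counterpart of (\ref{strict}) holds whenever $M$ is not conformal to the round sphere, by the theorems of Aubin and Schoen \cite{Aub76,Sch84}. The \emph{spinorial Yamabe problem} asks for the same conclusion here, at least for one of the two signs, and for the existence of a minimizer.

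Earlier work has produced a number of sufficient conditions. For conformally flat manifolds with invertible Dirac operator, Ammann, Humbert and Morel obtained the strict inequality for at least one sign whenever the \emph{mass endomorphism} is non-zero at some point \cite{AHM06}. This endomorphism is generically non-zero among metrics which are flat near a point, provided that $n\geq3$ and the index vanishes \cite{ADHH14}. Further cases include certain perturbations of the round metric \cite{IX23}; see also \cite{SX23} for solutions on products with a circle. More recently, the existence of minimizers on surfaces was studied under additional hypotheses in \cite{Mar26}, and the compactness question for (\ref{SY}) in \cite{WX26}. The results closest to ours are those of Ammann and Humbert \cite{AH06,AH08}, who found degenerating families of conformal structures along which the invariant \emph{tends} to $\lambda_0$. We are not aware of an earlier example, other than the sphere, where both invariants \emph{equal} $\lambda_0$. In this article we show that such examples exist in all dimensions, so that the problem has a negative answer:

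\begin{theorem*}
For every $n\geq 2$ and $k\geq 1$, the manifold $M=\#_k(S^1\times S^{n-1})$ carries a conformally flat metric $g$ and a spin structure $\sigma$ such that the Dirac operator is invertible,
\[
\lambda_{\min}^+(M,[g],\sigma)=\lambda_{\min}^-(M,[g],\sigma)=\lambda_0,
\]
and neither infimum is attained. Every non-zero solution of \emph{(\ref{SY})} on $M$ satisfies $\int_M|\psi|^{2n/(n-1)}>\lambda_0^n$. For $k=1$ one may take the Riemannian product of the unit sphere with any sufficiently long circle, equipped with the antiperiodic spin structure.
\end{theorem*}

On surfaces the phenomenon is stable under deformation, so that (\ref{strict}) is not even generically true:

\begin{theorem*}
On every closed surface of genus $k\geq1$ with an even spin structure, the conclusions of the preceding theorem hold for all conformal structures in a non-empty open subset of Teichm\"uller space.
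\end{theorem*}

For $n\geq 3$ our manifolds have $2^k$ spin structures, and we decide the question for each of them:

\begin{theorem*}
For $n\geq3$ the metric in the first theorem can be chosen so that $\lambda^+_{\min}<\lambda_0$ and $\lambda^-_{\min}<\lambda_0$ for each of the other $2^k-1$ spin structures.
\end{theorem*}

Our computation involves the pairing
\[
g(\xi_{\psi_1,\psi_2},X):=\Re\langle\psi_1,X\cdot\psi_2\rangle ,
\]
which Hofmann \cite{Hof22}, extending work of Friedrich and Kath, used to recover Sasakian structures from pairs of Killing spinors in arbitrary dimension. Two features of this pairing matter here: it vanishes on the diagonal, and it recovers a vector $V$ from the pair $(\psi,-V\cdot\psi)$. We apply it to the values of a single Killing spinor at the two ends of a thin handle. The resulting vector measures the interaction of a concentrated spinor with its own image through the handle. The first feature removes the term of the expected leading order, and the second computes the next term, whose sign turns out to be determined by the spin structure. When every handle has the repulsive sign, a blow-up argument excludes solutions of energy at most $\lambda_0^n$. The strategy of ruling out minimizers by blow-up and a sign condition is familiar from scalar problems, in particular from Druet's work \cite{Dru02}. Sums over a Kleinian group have likewise long been used in the Yamabe problem (see \cite{SY88}).

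The sections are arranged as follows. Section \ref{prelims} collects the known results we need. Section \ref{pairingsection} computes the pairing attached to a M\"obius transformation. Section \ref{schottkysection} introduces the manifolds and proves uniform estimates for their fundamental groups. Section \ref{interactionsection} expands the interaction energy, and Section \ref{gapsection} uses this to exclude solutions of small energy. Section \ref{examplesection} gives the examples and completes the proofs of the three theorems above.

\section{Preliminaries}\label{prelims}
Throughout, $n\geq2$ and
\[
p:=\frac{2n}{n-1},\qquad q:=\frac{2n}{n+1},\qquad N(\psi):=|\psi|^{p-2}\psi,\qquad \omega:=\Vol(S^{n-1}).
\]
We fix an irreducible complex Clifford module $\Sigma$ for $\R^n$, on which vectors act skew-Hermitianly with $X\cdot X=-|X|^2$. Changing the sign of the Clifford multiplication gives another such module, with the same action of $\Spin(n)$, and replaces $D$ by $-D$. Our arguments apply to either module, so it suffices to treat $\lambda^+_{\min}$.

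\subsection{The B\"ar--Hijazi--Lott Invariant}
Under a conformal change of metric, spinors $\psi$ are rescaled with weight $\frac{n-1}2$, and \emph{sources} $\varphi=D\psi$ with weight $\frac{n+1}{2}$. With these conventions $D$, $N$, $\|\psi\|_{p}$ and $\|\varphi\|_q$ are conformally invariant. The \emph{energy} of a solution of (\ref{SY}) is $\cE(\psi):=\int|\psi|^p$.

\begin{theorem}\label{ammann}
(Based on \cite{Amm03,AGHM08,Amm09}). Let $(M^n,g,\sigma)$ be a closed connected spin manifold with invertible Dirac operator. Then $\lambda^+_{\min}\leq\lambda_0$, and
\begin{equation}\label{variational}
\frac1{\lambda_{\min}^+}=\sup_{0\neq\varphi\in L^q}J(\varphi),\qquad J(\varphi):=\frac{\int_M\langle D^{-1}\varphi,\varphi\rangle}{\|\varphi\|_q^2}.
\end{equation}
If $\lambda_{\min}^+<\lambda_0$, then \emph{(\ref{SY})} has a $C^1$ solution of energy $(\lambda^+_{\min})^n$.
\end{theorem}

\subsection{Spinors on Euclidean Space}
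In stereographic coordinates, the inverse of the Dirac operator of $S^n$ is the bounded symmetric operator $G\colon L^q(\R^n,\Sigma)\to L^p(\R^n,\Sigma)$ given by
\begin{equation}\label{green}
(Gf)(x)=\frac1\omega\int_{\R^n}\frac{y-x}{|y-x|^n}\cdot f(y)\,dy.
\end{equation}
Since $\lambda^+_{\min}(S^n)=\lambda_0$ by the inequalities of Hijazi and B\"ar \cite{Hij86,Bar92}, formula (\ref{variational}) gives
\begin{equation}\label{sharp}
\int_{\R^n}\langle Gf,f\rangle\leq\lambda_0^{-1}\|f\|_q^2 .
\end{equation}
The difference of the kernels in (\ref{green}) at two points $x,x'$ lies in $L^{2n/(2n-1)}$. By scaling and H\"older's inequality,
\begin{equation}\label{morrey}
|Gf(x)-Gf(x')|\leq C\,|x-x'|^{1/2}\,\|f\|_{2n}\qquad\text{for all } f\in L^q\cap L^{2n}.
\end{equation}
Similarly, $\|Gf\|_\infty\leq C(\|f\|_q+\|f\|_{2n})$.

\begin{definition}\label{bubbledef}
A \emph{bubble} is a spinor field on $\R^n$ of the form
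\[
\Psi(x)=\Big(\frac n\rho\Big)^{\frac{n-1}2}\frac{(1-y)\cdot\Phi}{(1+|y|^2)^{n/2}},\qquad y=\frac{x-x_0}{\rho},
\]
where $x_0\in\R^n$, $\rho>0$, and $\Phi\in\Sigma$ has unit length.
\end{definition}
Bubbles are the conformal images of Killing spinors on the round sphere. They satisfy $\Psi=GN(\Psi)$ and $\cE(\Psi)=\lambda_0^n$, and these properties characterize them:

\begin{theorem}\label{groundstates}
(Based on \cite{BMW21}). A non-zero weak solution $\psi\in L^p(\R^n,\Sigma)$ of \emph{(\ref{SY})} satisfies $\cE(\psi)\geq\lambda_0^n$, with equality if and only if it is a bubble.
\end{theorem}

\subsection{M\"obius Transformations and their Spin Lifts}
Let $\Mob$ be the group of orientation preserving M\"obius transformations of $S^n=\R^n\cup\{\infty\}$ together with a lift to the spin structure. For $\gamma\in\Mob$ we write $|\gamma'(x)|$ for the conformal factor, and $\tilde\gamma(x)\in\Spin(n)$ for the given lift of $d\gamma_x/|\gamma'(x)|$. The group acts on spinors and on sources by
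\[
(\gamma_*\psi)(\gamma x)=|\gamma'(x)|^{-\frac{n-1}2}\tilde\gamma(x)\cdot\psi(x),\qquad
(\gamma_\# f)(\gamma x)=|\gamma'(x)|^{-\frac{n+1}2}\tilde\gamma(x)\cdot f(x).
\]
These actions are isometric on $L^p$ and $L^q$ respectively, and they satisfy $D\gamma_*=\gamma_\#D$ and $G\gamma_\#=\gamma_*G$.

Suppose that $\gamma\infty\neq\infty$, and put $a_\gamma:=\gamma^{-1}\infty$, $b_\gamma:=\gamma\infty$. Then there are $\delta_\gamma>0$, an orthogonal map $A_\gamma$ of determinant $-1$, and an odd element $X_\gamma\in\Pin(n)$ covering $A_\gamma$, such that
\begin{equation}\label{mobius}
\gamma x=b_\gamma+\delta_\gamma^2\frac{A_\gamma(x-a_\gamma)}{|x-a_\gamma|^2},\qquad
|\gamma'(x)|=\frac{\delta_\gamma^2}{|x-a_\gamma|^2},\qquad
\tilde\gamma(x)=X_\gamma\cdot\frac{x-a_\gamma}{|x-a_\gamma|}.
\end{equation}
Here a unit vector in $\Pin(n)$ covers the reflection in its orthogonal complement.

An element $\gamma$ is \emph{loxodromic} if it is conjugate to a map $x\mapsto e^{\ell}Ax$, with $\ell=\ell(\gamma)>0$ and $A\in\SO(n)$, equipped with a lift $R\in\Spin(n)$ of $A$. We denote by $c(\gamma)\in[-1,1]$ the scalar part of $R$ in the Clifford algebra. Both $\ell$ and $c$ are invariant under conjugation and inversion. We call $\gamma$ \emph{hyperbolic} if $A$ is the identity, in which case $R=c(\gamma)=\pm1$.

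Finally, $\Mob$ acts isometrically on the upper half-space $\Hyp^{n+1}$, whose distance we denote by $d$. The transformation (\ref{mobius}) sends $(y,t)$ to a point of height $\delta_\gamma^2t/(t^2+|y-a_\gamma|^2)$. The Poisson kernel
\[
u_P(x):=\frac{t}{t^2+|x-y|^2},\qquad P=(y,t)\in\Hyp^{n+1},
\]
satisfies $u_{\gamma P}(\gamma x)|\gamma'(x)|=u_P(x)$ and $u_P\leq e^{d(P,Q)}u_Q$.

\section{The Vector Induced by Two Values of a Killing Spinor}\label{pairingsection}
This section contains the algebra which produces the sign in our main theorems. We use the pointwise version of the associated vector field of \cite[Section 3]{Hof22}:

\begin{definition}
The \emph{associated vector} $\xi_{\Phi_1,\Phi_2}\in\R^n$ of $\Phi_1,\Phi_2\in\Sigma$ is defined by
\[
\langle\xi_{\Phi_1,\Phi_2},X\rangle=\Re\langle\Phi_1,X\cdot\Phi_2\rangle\qquad\text{for all }X\in\R^n.
\]
\end{definition}
It is real bilinear, and $|\xi_{\Phi_1,\Phi_2}|\leq|\Phi_1||\Phi_2|$. Since vectors act skew-Hermitianly we have $\xi_{\Phi,\Phi}=0$, and hence
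\begin{equation}\label{diagonal}
\xi_{\Phi_1,\Phi_2}=\xi_{\Phi_1-\Phi_2,\Phi_2}.
\end{equation}

\begin{lemma}\label{twopoint}
For each bubble $\Psi$ there is a continuous function $\beta>0$ on $\R^n$ such that
\[
\langle\xi_{\Psi(b),\Psi(a)},X\rangle=\beta(a)\beta(b)\,\langle X,a-b\rangle
\]
for all $a,b,X\in\R^n$ with $a-b\in\R X$. If $n=2$ the identity holds for all $a,b,X$.
\end{lemma}
\begin{proof}
After a translation and a dilation we may assume that $x_0=0$ and $\rho=1$. Put $\beta(x):=n^{(n-1)/2}(1+|x|^2)^{-n/2}$. Using $\Re\langle Y\cdot\Phi,Z\cdot\Phi\rangle=\langle Y,Z\rangle$ for vectors $Y,Z$, we calculate:
\[
\Re\langle(1-b)\cdot\Phi,X\cdot(1-a)\cdot\Phi\rangle=\langle X,a\rangle-\langle X,b\rangle-\Re\langle\Phi,b\cdot X\cdot a\cdot\Phi\rangle .
\]
Under either hypothesis $b\wedge X\wedge a=0$. Therefore $b\cdot X\cdot a$ is a vector, and the last term vanishes.
\end{proof}

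\begin{lemma}\label{tracelemma}
Let $\gamma\in\Mob$ be loxodromic with $\gamma\infty\neq\infty$, and suppose that $\gamma$ is hyperbolic or that $n=2$. Then $X_\gamma$ is a unit vector, and every bubble $\Psi$ satisfies
\begin{equation}\label{traceformula}
\langle\xi_{\Psi(b_\gamma),\Psi(a_\gamma)},X_\gamma\rangle=2\beta(a_\gamma)\beta(b_\gamma)\,\delta_\gamma\cosh\big(\tfrac{\ell(\gamma)}2\big)\,c(\gamma).
\end{equation}
\end{lemma}
\begin{proof}
We drop the subscript $\gamma$. At the repelling fixed point $x_-$ we have $|\gamma'(x_-)|=e^\ell$, so $x_--a=\delta e^{-\ell/2}\nu$ for a unit vector $\nu$. By the chain rule, $R':=\tilde\gamma(x_-)=X\cdot\nu$ is conjugate in $\Spin(n)$ to the element $R$ in the definition of $c(\gamma)$. If $\gamma$ is hyperbolic then $R'=\pm1$, hence $X=\mp\nu$. If $n=2$ then every odd element of $\Pin(2)$ is a unit vector. In both cases $A$ is the reflection in $X^\perp$, and taking scalar parts gives $c(\gamma)=-\langle X,\nu\rangle$.

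The equation $\gamma x_-=x_-$ reads $x_--b=\delta e^{\ell/2}A\nu$. Thus
\[
a-b=\delta\big(e^{\ell/2}A\nu-e^{-\ell/2}\nu\big),\qquad \langle X,a-b\rangle=2\delta\cosh(\tfrac\ell2)\,c(\gamma).
\]
In the hyperbolic case $a-b\in\R X$, so Lemma \ref{twopoint} applies in both cases.
\end{proof}

The vector $X_\gamma$ enters the analysis through the following exact formula:
\begin{lemma}\label{monopole}
Let $\gamma\in\Mob$ with $\gamma\infty\neq\infty$, and let $f\in L^q\cap L^\infty$. Then $\gamma_\#f\in L^1$ and
\[
\int_{\R^n}\gamma_\#f=\omega\,\delta_\gamma^{n-1}X_\gamma\cdot(Gf)(a_\gamma).
\]
\end{lemma}
\begin{proof}
By a change of variables and (\ref{mobius}), the left hand side equals
\[
\int|\gamma'(x)|^{\frac{n-1}2}\tilde\gamma(x)\cdot f(x)\,dx=\delta_\gamma^{n-1}X_\gamma\cdot\int\frac{x-a_\gamma}{|x-a_\gamma|^n}\cdot f(x)\,dx.
\]
The last integral converges absolutely, and the result follows from (\ref{green}).
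\end{proof}

\section{Schottky Manifolds with Long Handles}\label{schottkysection}
We fix $k\geq1$ and $0<\alpha<\pi$. In this section $C$ denotes positive constants depending only on $n,k,\alpha$, and $x\asymp y$ means $C^{-1}y\leq x\leq Cy$. The parameter $L$ is always assumed to be large in terms of $n,k,\alpha$.

\begin{definition}\label{systemdef}
Elements $\gamma_1,\dots,\gamma_k\in\Mob$ form an \emph{$(L,\alpha)$-system} if there is a point $O\in\Hyp^{n+1}$ such that the $2k$ segments $[O,\gamma_i^{\pm1}O]$ have lengths in $(L-1,L+1)$ and make pairwise angles greater than $\alpha$. The system is \emph{untwisted} if $n=2$, or if every non-trivial element of $\Gamma:=\langle\gamma_1,\dots,\gamma_k\rangle$ is hyperbolic.
\end{definition}

For large $L$ the bisectors of the $2k$ segments cut out disjoint closed balls in $S^n$, which are paired by the $\gamma_i$. Hence $\Gamma$ is a classical Schottky group (see e.g.\@ \cite{Mas88}). It is free on the $\gamma_i$, its non-trivial elements are loxodromic, and it acts freely and cocompactly on the complement $\Omega$ of its limit set $\Lambda$. The quotient
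\[
M_\Gamma:=\Omega/\Gamma\cong\#_k(S^1\times S^{n-1})
\]
inherits a flat conformal structure and, since $\Gamma\subset\Mob$, a spin structure. We identify spinors and sources on $M_\Gamma$ with $\Gamma$-invariant ones on $\Omega$.

Let $\cC\subset\Hyp^{n+1}$ be the convex hull of $\Lambda$. Let $\cT$ be the tree formed by the $\Gamma$-translates of the segments $[O,\gamma_iO]$, with its arclength measure. We call an element of $\Gamma$ \emph{short} if it is conjugate in $\Gamma$ to some $\gamma_i^{\pm1}$.

\begin{lemma}\label{treelemma}
For an $(L,\alpha)$-system and all $P,Q\in\cC$, the following hold:
\begin{enumerate}[(i)]
\item The Hausdorff distance between $\cT$ and $\cC$ is at most $C$, and $d(P,\Gamma Q)\leq 3L$.
\item Every $\gamma\neq1$ has $\ell(\gamma)\geq L-C$. If $\gamma\neq1$ is not short, then $\ell(\gamma)\geq2L-C$.
\item There is a short element $\gamma$ with $d(P,\gamma P)\leq L+C$.
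\item For $s\geq\frac14$ and $0\leq r\leq3L$,
\[
\sum_{\gamma\,:\,d(P,\gamma Q)\geq r}e^{-s\,d(P,\gamma Q)}\leq Ce^{-sr}.
\]
\item For $s\geq\frac12$ we have $\int_{\cT}e^{-s\,d(P,Z)}\,dZ\leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two standard facts from hyperbolic geometry (see \cite[Chap.\@ III.H.1]{BH99} and \cite[Section 2.5]{Bow95}). First, a piecewise geodesic with sufficiently long pieces and angles at least $\alpha$ is within Hausdorff distance $C$ of the geodesic with the same endpoints, and is longer than it by at most $C$ per corner. Second, $\cC$ lies within a bounded distance of the union of the geodesics joining points of $\Lambda$.

The first fact applies to all reduced paths in $\cT$. Every edge lies on a bi-infinite reduced path, and any two limit points are joined by one, so we obtain the first part of (i). In particular every point of $\cC$ is within $\frac L2+C$ of $\Gamma O$, which gives the second part. We also obtain $d(O,\gamma O)\geq(L-C)|\gamma|$, where $|\gamma|$ is the word length. Applying this to the powers of a cyclically reduced word gives (ii).

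A point $Z\in[O,\gamma_iO]$ satisfies $d(Z,\gamma_iZ)\leq d(Z,\gamma_iO)+d(O,Z)\leq L+1$, so (iii) follows from (i).

For (iv), translate $P$ and $Q$ separately into the ball of radius $L$ about $O$. For $m\geq0$, the inequality $d(P,\gamma Q)\leq mL$ then forces $|\gamma|\leq2m+4$. Hence it has at most $(2k+1)^{2m+4}$ solutions, and the sum is at most
\[
\sum_{m=0}^\infty(2k+1)^{2m+12}e^{-s(r+mL)}\leq Ce^{-sr}.
\]

For (v), let $e$ be an edge of $\cT$ and let $Z_e\in e$ be its closest point to $P$. For $Z\in e$ we have $d(P,Z)\geq\max\{d(P,e),d(Z_e,Z)\}$, so the integral over $e$ is at most $Ce^{-d(P,e)/4}$. By the preceding count, at most $C(2k+1)^{2m}$ edges satisfy $d(P,e)\leq mL$. Summing over the edges gives the result.
\end{proof}

Define $U(x):=\sup_{P\in\cC}u_P(x)$. This function is positive and continuous on $\Omega\cap\R^n$, it is infinite on $\Lambda\cap\R^n$, and $U(\gamma x)|\gamma'(x)|=U(x)$ for $\gamma\in\Gamma$. The construction commutes with conjugation of $\Gamma$, so $U^2|dx|^2$ defines a continuous metric in the conformal class of $M_\Gamma$.

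If $\infty\in\Omega$, then $\cC$ has a point of maximal height. After a translation it takes the form
\[
P_*=(0,h),
\]
and we then say that $\Gamma$ is in \emph{normal position, of height $h$}. By convexity, $\cC$ is contained in $\{|y|^2+t^2\leq h^2\}$. Since $\cosh d(P_*,(y,t))=(|y|^2+h^2+t^2)/2ht$, it follows that
\begin{equation}\label{height}
t\asymp h\,e^{-d(P_*,P)}\qquad\text{for all }P=(y,t)\in\cC.
\end{equation}
It also follows that
\begin{equation}\label{Udecay}
\lim_{x\to\infty}|x|^2U(x)=h,\qquad U(x)\leq 4h|x|^{-2}\quad\text{for }|x|\geq2h.
\end{equation}
We write $d_\gamma:=d(P_*,\gamma P_*)\geq\ell(\gamma)$, and we use the Ford domain
\[
F:=\{x\in\Omega\cap\R^n\colon |x-a_\gamma|\geq\delta_\gamma\ \text{ for all }\gamma\neq1\}.
\]
For $x\in\Omega\setminus\Gamma\infty$ the function $\gamma\mapsto|\gamma'(x)|$ has a maximum, and for almost all $x$ it is attained only once. Hence the sets $\gamma F$ partition $\Omega$ up to a null set.

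\begin{proposition}\label{fordprop}
For an $(L,\alpha)$-system in normal position, the following hold:
\begin{enumerate}[(i)]
\item $\int_{\R^n}U^{\frac{n+1}2}\leq Ch^{\frac{n-1}2}$. In particular $\Lambda$ is a null set.
\item For $\gamma\neq1$ we have $|a_\gamma|,|b_\gamma|<2h$, $\delta_\gamma<h$, and $\delta_\gamma\asymp he^{-d_\gamma/2}$.
\item $\sum_{\gamma\neq1}\delta_\gamma^{s}\leq C(he^{-L/2})^s$ for $\frac12\leq s\leq n$.
\item On $F$ we have $U\leq e^{3L}/h$ and $\sum_{\gamma\neq1}|\gamma'|^{\frac{n-1}2}\leq C$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By Lemma \ref{treelemma}(i) and the inequality $u_P\leq e^{d(P,Z)}u_Z$, we have $U^{(n+1)/2}\leq C\int_\cT u_Z^{(n+1)/2}dZ$ pointwise. If $Z$ has height $t$ then $\int u_Z^{(n+1)/2}dx=Ct^{(n-1)/2}$. The estimate (\ref{height}) extends to $\cT$ by Lemma \ref{treelemma}(i), so the claim follows from Lemma \ref{treelemma}(v).

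(ii) The repelling fixed point of $\gamma$ lies in $\Lambda\subset\overline{B(0,h)}$ and in $B(a_\gamma,\delta_\gamma)$, so $|a_\gamma|<h+\delta_\gamma$. The point $\gamma P_*\in\cC$ has height $t=\delta_\gamma^2h/(h^2+|a_\gamma|^2)$. If $\delta_\gamma\geq h$, then $t\geq h/5$, and (\ref{height}) contradicts $d_\gamma\geq L-C$. Hence $\delta_\gamma<h$, $|a_\gamma|<2h$ and $t\asymp\delta_\gamma^2/h$. The remaining assertions follow from (\ref{height}) and $b_\gamma=a_{\gamma^{-1}}$.

(iii) This follows from (ii) and Lemma \ref{treelemma}(ii),(iv).

(iv) Let $x\in F$ and $s=\frac{n-1}2$. Applying (\ref{height}) after moving $x$ to $\infty$, we find $P_x\in\cC$ such that $u_P(x)\asymp U(x)e^{-d(P_x,P)}$ for all $P\in\cC$. Lemma \ref{treelemma}(iv), with $r=d(P_x,\Gamma P_*)$, then gives
\begin{equation}\label{summax}
\sum_{\gamma}u_{\gamma P_*}(x)^s\leq C\max_\gamma u_{\gamma P_*}(x)^s.
\end{equation}
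For $\gamma\neq1$ we have $|\gamma x-b_\gamma|\leq\delta_\gamma$, hence $|\gamma x|\leq3h$. The identity $u_{\gamma^{-1}P_*}(x)=u_{P_*}(\gamma x)|\gamma'(x)|$ now shows that
\[
\frac{|\gamma'(x)|}{10h}\leq u_{\gamma^{-1}P_*}(x)\leq\frac{|\gamma'(x)|}h\leq\frac1h .
\]
Since also $u_{P_*}\leq1/h$, the second bound follows from (\ref{summax}), and the first from Lemma \ref{treelemma}(i).
\end{proof}

As a consequence, the Dirac operator of $M_\Gamma$ is inverted by the Euclidean kernel:
\begin{lemma}\label{representation}
Let $\Gamma$ be in normal position, and let $\psi$ be a continuous spinor on $M_\Gamma$ such that $\varphi=D\psi$ is bounded on $M_\Gamma$. Then the lift of $\varphi$ lies in $L^1(\R^n)$, and $\psi=G\varphi$, where $G$ is given by the integral \emph{(\ref{green})}. Moreover
\begin{equation}\label{atinfinity}
\Big|\int_{\R^n}\varphi\,\Big|=\omega\lim_{x\to\infty}|x|^{n-1}|\psi(x)|.
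\end{equation}
In particular, $D$ is invertible on $M_\Gamma$.
\end{lemma}
\begin{proof}
Choose $0\leq\chi\in C_c^\infty(\Omega)$ with $\sum_\gamma\chi\circ\gamma=1$. On $\Omega$ we have $\psi=\sum\gamma_*(\chi\psi)$ and $\varphi=\sum\gamma_\#D(\chi\psi)$. By invariance and compactness of $M_\Gamma$, the corresponding sums of absolute values are bounded by multiples of $U^{(n-1)/2}$ and $U^{(n+1)/2}$. By Proposition \ref{fordprop}(i), the two series converge in $L^1_\loc(\R^n)$ and in $L^1(\R^n)$ respectively. Hence $D\psi=\varphi$ holds distributionally on all of $\R^n$.

By (\ref{Udecay}) we have $\psi=O(|x|^{1-n})$ and $\varphi=O(|x|^{-n-1})$ at infinity. Thus $\psi-G\varphi$ is harmonic and tends to zero, so it vanishes. Letting $x\to\infty$ in (\ref{green}) gives (\ref{atinfinity}), and taking $\varphi=0$ gives $\ker D=0$.
\end{proof}

\section{The Interaction of a Bubble with its Images}\label{interactionsection}
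We now consider a sequence of untwisted $(L,\alpha)$-systems in normal position, with $L\to\infty$ and with heights $h$ bounded above. The heights are allowed to tend to zero. We suppress the sequence index. From here on, constants may depend on the sequence, but not on the index or on $\gamma\in\Gamma$, and all $o(\cdot)$ terms are uniform in $\gamma$. We set
\[
K:=h^ne^{-(n-1)L/2}.
\]

\begin{proposition}\label{interaction}
Let $\Psi$ be a bubble, and let $f$ be a sequence of sources which is bounded in $L^\infty(\R^n)$ and converges to $N(\Psi)$ in $L^q$. Suppose that $f=f_0+f_1$ with $f_0,f_1\in L^q$ and
\[
Gf_0\to\Psi\ \text{ in }C^1_\loc(\R^n),\qquad \|f_1\|_{2n}=o(h^{1/2}).
\]
Then the quantity $I(f):=\sum_{\gamma\neq1}\Re\int\langle Gf,\gamma_\#f\rangle$ satisfies
\begin{equation}\label{expansion}
I(f)=\sum_{\gamma\neq1}\kappa_\gamma\,c(\gamma)+o(K),\qquad\text{where}\quad 0<\kappa_\gamma\asymp h^ne^{(\ell(\gamma)-nd_\gamma)/2}.
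\end{equation}
Furthermore, for any constant $C_0$, the terms with $d_\gamma\geq2L-C_0$ contribute $o(K)$ to the sum.
\end{proposition}
\begin{proof}
Put $w:=Gf$. Since $f\to N(\Psi)$ in $L^q\cap L^{2n}$, we have $w\to\Psi$ uniformly, and $w$ is uniformly $\frac12$-H\"older by (\ref{morrey}). Fix $\gamma\neq1$ and drop it from the subscripts. Since $|\gamma x-b|=\delta^2/|x-a|$, a change of variables gives
\[
\int|w(y)-w(b)|\,|\gamma_\#f(y)|\,dy\leq C\int\Big(\frac{\delta^2}{|x-a|}\Big)^{\frac12}\Big(\frac{\delta}{|x-a|}\Big)^{n-1}|f(x)|\,dx\leq C\delta^n.
\]
In the last step we used the $L^\infty$ bound on $f$ for $|x-a|\leq1$ and the $L^q$ bound elsewhere. By Lemma \ref{tracelemma} the element $X$ is a unit vector, so Lemma \ref{monopole} yields
\begin{equation}\label{onehandle}
\Re\int\langle w,\gamma_\#f\rangle=\omega\,\delta^{n-1}\Big(\langle\xi_{w(b),w(a)},X\rangle+O(\delta)\Big).
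\end{equation}

By Proposition \ref{fordprop}, we have $\delta\leq Che^{-L/2}=o(h)$, the points $a,b$ stay in a fixed ball, and $|a-b|\leq4h$. Applying the $C^1$ convergence to $Gf_0$ and (\ref{morrey}) to $Gf_1$, we find
\[
w(b)-w(a)=\Psi(b)-\Psi(a)+o(h),\qquad \Psi(b)-\Psi(a)=O(h).
\]
Using (\ref{diagonal}) twice, together with $w(a)=\Psi(a)+o(1)$, we obtain
\[
\xi_{w(b),w(a)}=\xi_{w(b)-w(a),w(a)}=\xi_{\Psi(b)-\Psi(a),\Psi(a)}+o(h)=\xi_{\Psi(b),\Psi(a)}+o(h).
\]
By (\ref{traceformula}), the expression (\ref{onehandle}) therefore equals $\kappa_\gamma c(\gamma)+\delta_\gamma^{n-1}o(h)$, where
\[
\kappa_\gamma:=2\omega\,\beta(a_\gamma)\beta(b_\gamma)\,\delta_\gamma^n\cosh\big(\tfrac{\ell(\gamma)}2\big).
\]
The size of $\kappa_\gamma$ follows from Proposition \ref{fordprop}(ii), and the errors sum to $o(K)$ by Proposition \ref{fordprop}(iii).

Finally, $\ell(\gamma)\leq d_\gamma$ gives $\kappa_\gamma\leq Ch^ne^{-(n-1)d_\gamma/2}$. By Lemma \ref{treelemma}(iv), the terms with $d_\gamma\geq2L-C_0$ contribute $O(h^ne^{-(n-1)L})=o(K)$.
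\end{proof}

\begin{remark}
Without the cancellation (\ref{diagonal}), the convergence $w\to\Psi$ would determine the bracket in (\ref{onehandle}) only up to $o(1)$. This is not enough when $h\to0$, that is, when the bubble concentrates at a point of $M_\Gamma$ on a scale much smaller than the width of the handles.
\end{remark}

We record how $I(f)$ relates to the functional $J$. Let $\varphi$ be a bounded source on $M_\Gamma$ and put $f:=1_F\varphi$. Then $f\in L^q\cap L^\infty$ by Proposition \ref{fordprop}(iv), and $\varphi=\sum_\gamma\gamma_\#f$ in $L^1(\R^n)$. Lemma \ref{representation} and Fubini's theorem give
\begin{equation}\label{unfolding}
\int_{M_\Gamma}\langle D^{-1}\varphi,\varphi\rangle=\Re\int_{\R^n}\langle G\varphi,f\rangle=\Re\int_{\R^n}\langle Gf,\varphi\rangle=\int_{\R^n}\langle Gf,f\rangle+I(f).
\end{equation}

\section{Non-Existence of Solutions of Small Energy}\label{gapsection}
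We can now prove the main result of the paper:

\begin{theorem}\label{gaptheorem}
There is a constant $L_0=L_0(n,k,\alpha)$ with the following property. Let $\gamma_1,\dots,\gamma_k$ be an untwisted $(L,\alpha)$-system with $L\geq L_0$ and $c(\gamma_i)\leq-\frac12$ for all $i$. Then every non-zero $C^1$ solution of \emph{(\ref{SY})} on $M_\Gamma$ has energy strictly greater than $\lambda_0^n$.
\end{theorem}
\begin{proof}
Suppose not. Then there is a sequence of such systems with $L\to\infty$, carrying non-zero solutions $\psi$ with $\cE(\psi)\leq\lambda_0^n$. Put $\varphi:=N(\psi)=D\psi$. We pass to subsequences freely.

\underline{Step 1: Normalization.} The ratio $|\psi|^{2/(n-1)}/U$ is a continuous function on $M_\Gamma$. We conjugate $\Gamma$ so that this function attains its maximum at $\infty\in\Omega$, and we translate to normal position. After a dilation we may also assume that $|x|^{n-1}|\psi(x)|\to1$ as $x\to\infty$. By (\ref{Udecay}) the maximum equals $1/h$, so $|\varphi|\leq(U/h)^{(n+1)/2}$. Now (\ref{atinfinity}) and Proposition \ref{fordprop}(i) give
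\[
\omega=\Big|\int\varphi\,\Big|\leq h^{-\frac{n+1}2}\int U^{\frac{n+1}2}\leq\frac Ch .
\]
Hence $h\leq C$, and we are in the setting of Section \ref{interactionsection}. By (\ref{Udecay}) we also have
\begin{equation}\label{tail}
|\varphi(x)|\leq C|x|^{-n-1}\qquad\text{for }|x|\geq2h.
\end{equation}
Put $f:=1_F\varphi$ and $w:=Gf$, so that $\|f\|_q^q=\cE(\psi)\leq\lambda_0^n$.

\underline{Step 2: Convergence to a bubble.} For $\gamma\neq1$, the source $\gamma_\#f$ has the same $L^q$ norm as $f$ and is supported in $\overline{B(b_\gamma,\delta_\gamma)}$. By H\"older's inequality and Proposition \ref{fordprop}(iii),
\begin{equation}\label{L1small}
\|\varphi-f\|_1\leq C\sum_{\gamma\neq1}\delta_\gamma^{\frac{n-1}2}\to0,\qquad \Vol(\R^n\setminus F)\leq C\sum_{\gamma\neq1}\delta_\gamma^n\to0.
\end{equation}
Let $f_\infty$ be a weak limit of $f$ in $L^q$. By (\ref{tail}) and (\ref{L1small}) we have $|\int f_\infty|=\lim|\int\varphi|=\omega$, so $f_\infty\neq0$.

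The operator $G$ is compact from $L^q$ to $L^1_\loc$, so $w\to\Psi:=Gf_\infty$ in $L^1_\loc$. By Lemma \ref{representation} and (\ref{L1small}), we also have $\psi-w=G(\varphi-f)\to0$ in $L^1_\loc$. Thus $f=1_FN(\psi)\to N(\Psi)$ almost everywhere along a subsequence, and so $f_\infty=N(\Psi)$. This shows that $\Psi\in L^p$ is a non-zero solution of (\ref{SY}) on $\R^n$. By Theorem \ref{groundstates},
\[
\lambda_0^n\leq\|f_\infty\|_q^q\leq\liminf\|f\|_q^q\leq\limsup\|f\|_q^q\leq\lambda_0^n .
\]
Hence $\Psi$ is a bubble, and $f\to N(\Psi)$ strongly in $L^q$.

\underline{Step 3: A uniform bound.} Each $f$ is bounded by Proposition \ref{fordprop}(iv), so $W:=\sup|w|$ is finite for each term of the sequence. Set
\[
m(x):=\sum_{\gamma\neq1}\min\Big\{1,\Big(\frac{\delta_\gamma}{|x-a_\gamma|}\Big)^{n-1}\Big\}.
\]
On $F$ we have $m=\sum_{\gamma\neq1}|\gamma'|^{(n-1)/2}\leq C$. Now $\psi=\sum_\gamma G\gamma_\#f=\sum_\gamma\gamma_*w$, and $|(\gamma^{-1})_*w|\leq W|\gamma'|^{(n-1)/2}$. Therefore
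\begin{equation}\label{remainder}
|\psi-w|\leq Wm\leq CW\qquad\text{almost everywhere on }F,
\end{equation}
and in particular $|f|\leq CW^{p-1}$.

Let $\varepsilon(r)$ be the supremum of $\|f\|_{L^q(B(x,r))}$ over all $x$ and all terms of the sequence. By the strong convergence in Step 2, $\varepsilon(r)\to0$ as $r\to0$. For $\rho,r>0$ we cover the domain of integration in (\ref{green}) by the regions $|y-x|\leq\rho$, $\rho<|y-x|\leq r$ and $|y-x|>r$, the second of which may be empty. H\"older's inequality gives
\[
W\leq C\rho W^{p-1}+C\rho^{-\frac{n-1}2}\varepsilon(r)+Cr^{-\frac{n-1}2}.
\]
With $\rho=\theta W^{-2/(n-1)}$ this becomes
\[
W\leq C\big(\theta+\theta^{-\frac{n-1}2}\varepsilon(r)\big)W+Cr^{-\frac{n-1}2}.
\]
Choosing first $\theta$ and then $r$ small, we conclude that $W$ is bounded along the sequence. Hence so is $\|f\|_\infty$.

\underline{Step 4: The interaction is negative.} Put $f_0:=N(w)$ and $f_1:=f-f_0$. By Steps 2 and 3 and (\ref{morrey}), the sequence $w$ converges to $\Psi$ in $L^p\cap L^\infty$ and is bounded in $C^{1/2}$. The map $N$ is Lipschitz on bounded sets, so $f_0$ converges to $N(\Psi)$ in $L^q\cap L^\infty$ and is bounded in $C^{1/2}$. Hence $Gf_0\to\Psi$ uniformly. By the interior Schauder estimate for $D$, the sequence $Gf_0$ is bounded in $C^{1,1/2}_\loc$, so the convergence holds in $C^1_\loc$.

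On $F$ we have $|f_1|=|N(\psi)-N(w)|\leq Cm$ by (\ref{remainder}). Almost everywhere outside $F$ we have $m\geq1$ and $|f_1|=|N(w)|\leq C$. The summand of $m$ indexed by $\gamma$ has $L^{2n}$ norm $C\delta_\gamma^{1/2}$, so Proposition \ref{fordprop}(iii) gives
\[
\|f_1\|_{2n}\leq C\sum_{\gamma\neq1}\delta_\gamma^{1/2}\leq Ch^{1/2}e^{-L/4}=o(h^{1/2}).
\]

Thus Proposition \ref{interaction} applies. By Lemma \ref{treelemma}(ii), the elements which are not short contribute $o(K)$ to (\ref{expansion}). Every short element has $c(\gamma)\leq-\frac12$. By Lemma \ref{treelemma}(ii),(iii), at least one of them satisfies $L-C\leq\ell(\gamma)\leq d_\gamma\leq L+C$, and for this element $\kappa_\gamma\asymp K$. Consequently
\[
I(f)\leq-C^{-1}K+o(K)<0
\]
for large $L$.

\underline{Step 5: Conclusion.} Combining (\ref{unfolding}) with the sharp inequality (\ref{sharp}), we obtain
\[
\cE(\psi)=\int_{M_\Gamma}\langle\psi,\varphi\rangle<\int_{\R^n}\langle Gf,f\rangle\leq\lambda_0^{-1}\|f\|_q^2=\lambda_0^{-1}\cE(\psi)^{1+\frac1n}.
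\]
Hence $\cE(\psi)>\lambda_0^n$, which is a contradiction.
\end{proof}

\begin{corollary}\label{maincor}
Under the hypotheses of Theorem \ref{gaptheorem}, we have $\lambda^+_{\min}(M_\Gamma)=\lambda^-_{\min}(M_\Gamma)=\lambda_0$, and neither infimum is attained.
\end{corollary}
\begin{proof}
The Dirac operator is invertible by Lemma \ref{representation}. If $\lambda_{\min}^+<\lambda_0$, then Theorem \ref{ammann} gives a non-zero solution of energy less than $\lambda_0^n$, contradicting Theorem \ref{gaptheorem}. Hence $\lambda^+_{\min}=\lambda_0$.

Suppose that a metric of unit volume in the conformal class has a non-zero eigenspinor with $D\psi=\lambda_0\psi$. By H\"older's inequality, $J(D\psi)=\|\psi\|_2^2/(\lambda_0\|\psi\|_q^2)\geq1/\lambda_0$, so $\varphi=D\psi$ maximizes $J$. The Euler--Lagrange equation says that $\psi$ is a positive constant multiple of $|\varphi|^{q-2}\varphi$. Hence a constant multiple of $\psi$ solves (\ref{SY}). For solutions we have $J=\cE^{-1/n}$, so its energy is $\lambda_0^n$, again contradicting Theorem \ref{gaptheorem}.

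The statements for $\lambda^-_{\min}$ follow by changing the sign of the Clifford multiplication.
\end{proof}

\section{Examples and Dependence on the Spin Structure}\label{examplesection}
It remains to exhibit systems satisfying the hypotheses of Theorem \ref{gaptheorem}. Fix a totally geodesic plane $\Hyp^2\subset\Hyp^{n+1}$, a point $O\in\Hyp^2$, and $k$ distinct geodesics in $\Hyp^2$ through $O$. Let $\gamma_i$ be the hyperbolic translation of length $L$ along the $i$th geodesic. For $\epsilon\in\{\pm1\}^k$, choose the lifts with $c(\gamma_i)=\epsilon_i$, and denote the resulting spin manifold by $M_{L,\epsilon}$.

The $\gamma_i$ form an $(L,\alpha)$-system for some $\alpha$ independent of $L$. Every element of $\Gamma$ preserves $\Hyp^2$, its orientation, and its parallel normal vector fields. Hence every non-trivial element is hyperbolic, and the system is untwisted. The conformal manifold underlying $M_{L,\epsilon}$ does not depend on $\epsilon$. For $n\geq3$ its fundamental group is $\Gamma$, so the $2^k$ choices of $\epsilon$ give all of its spin structures.

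\begin{theorem}\label{dichotomy}
Let $n\geq2$ and $k\geq1$. For all sufficiently large $L$ the following hold:
\begin{enumerate}[(i)]
\item If $\epsilon=(-1,\dots,-1)$, then $\lambda^\pm_{\min}(M_{L,\epsilon})=\lambda_0$, neither infimum is attained, and \emph{(\ref{SY})} has no non-zero solution of energy at most $\lambda_0^n$.
\item For every other $\epsilon$ we have $\lambda^\pm_{\min}(M_{L,\epsilon})<\lambda_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) follows from Theorem \ref{gaptheorem} and Corollary \ref{maincor}.

For (ii), suppose that $\epsilon_1=1$, and let $L\to\infty$ along any sequence. Take a geodesic perpendicular to $\Hyp^2$ through the midpoint of $[O,\gamma_1O]$, and move one of its endpoints to $\infty$. The midpoint lies in $\cC\subset\Hyp^2$, so it becomes the highest point of $\cC$. We may therefore assume that it is $P_*$, with $h=1$.

We have $d_{\gamma_1^{\pm1}}=\ell(\gamma_1)=L$. For any other $\gamma\neq1$, the reduced path in $\cT$ from $P_*$ to $\gamma P_*$ has length $jL$ for an integer $j\geq2$. It has at most $j$ corners, and its pieces have length at least $L/2$. As in the proof of Lemma \ref{treelemma}, this gives $d_\gamma\geq2L-C$.

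Fix a bubble $\Psi$, and put $f:=1_FN(\Psi)$, $f_0:=N(\Psi)$ and $f_1:=f-f_0$. By Proposition \ref{fordprop}(iii),
\[
v:=\Vol(\R^n\setminus F)\leq Ce^{-nL/2}=o(K).
\]
In particular $\|f_1\|_{2n}\to0$, and Proposition \ref{interaction} gives $I(f)\geq C^{-1}K$ for large $L$. Moreover
\[
\int\langle Gf,f\rangle=\lambda_0^n+2\Re\int\langle\Psi,f_1\rangle+\int\langle Gf_1,f_1\rangle=\lambda_0^n+O(v)+O(v^{1+\frac1n}),
\]
while $\|f\|_q^2\leq\lambda_0^{n+1}$. Since $|f|\leq Cu_{P_*}^{(n+1)/2}\leq CU^{(n+1)/2}$, the sum $\varphi:=\sum_\gamma\gamma_\#f$ is a bounded source on $M_{L,\epsilon}$. By (\ref{unfolding}),
\[
J(\varphi)\geq\frac{\lambda_0^n+C^{-1}K-o(K)}{\lambda_0^{n+1}}>\frac1{\lambda_0}
\]
for large $L$. The result follows from (\ref{variational}), applied to both signs of the Clifford multiplication.
\end{proof}

For $k=1$ the generator is conjugate to $x\mapsto e^Lx$, so the manifold is conformal to the product $(\R/L\Z)\times S^{n-1}$. The lift $\epsilon_1=-1$ corresponds to spinors which are antiperiodic along the circle. This completes the proofs of the first and third theorems of the introduction. We conclude with the second:

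\begin{theorem}
Let $(M,\sigma)$ be a closed surface of genus $k\geq1$ with an even spin structure. There is a non-empty open subset of the Teichm\"uller space of $M$ on which $D$ is invertible and the conclusions of Theorem \ref{dichotomy}\emph{(i)} hold.
\end{theorem}
\begin{proof}
Take $n=2$ and $L\geq L_0$, and consider the generators of $M_{L,(-1,\dots,-1)}$. Being an $(L,\alpha)$-system with $c(\gamma_i)<-\frac12$ for all $i$ is an open condition on $(\gamma_1,\dots,\gamma_k)\in\Mob^k$. Since $n=2$, every such system is untwisted. Thus Theorem \ref{gaptheorem} and Corollary \ref{maincor} apply to all nearby marked Schottky groups.

Teichm\"uller space covers the space of conjugacy classes of marked Schottky groups (see \cite{Hej75}; for $k=1$ the covering is $\tau\mapsto e^{2\pi i\tau}$). We therefore obtain an open set of conformal structures, on which the spin structure is locally constant. This spin structure is even, because $\ker D=0$. Finally, any two even spin structures on $M$ are related by an orientation preserving diffeomorphism \cite{Ati71}.
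\end{proof}

\begin{remark}
Since $\lambda^+_{\min}\leq\lambda_0$ always holds, our examples maximize $\lambda^+_{\min}$ among all conformal classes. The spinorial $\tau$-invariant of these spin manifolds (see \cite{AH08}) is therefore attained. For even spin surfaces it is attained on a set with non-empty interior.
\end{remark}

\begin{remark}
The constant $L_0$ comes from a compactness argument and is not effective. Theorem \ref{gaptheorem} does not exclude solutions of (\ref{SY}) of higher energy. All of our examples are conformally flat, and we make no claim about (\ref{strict}) for manifolds which are not.
\end{remark}

\end{document}
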